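\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Rep}{Rep}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Quantum expanders and a residually finite\\ property (T) quantum group of type $SU(3)$}
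\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brannan, Culf and Vernooij showed that an infinite residually finite discrete quantum group with property (T) yields quantum expanders, but the only examples available were built from groups. We construct a residually finite discrete quantum group with property (T) whose compact dual has the fusion rules of $SU(3)$. Its Hopf $*$-algebra has an inner faithful representation of dimension seven. This representation comes from a solution of the Yang--Baxter equation with spectral parameter in a finite group, which we derive from the finite quantum dilogarithm of Radchenko and Wheeler. As applications we obtain explicit quantum expanders that stay a positive distance from all mixed unitary channels, and an irreducible hyperfinite subfactor with the standard invariant of $SU_q(3)$.
\end{abstract}

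\section{Introduction}

Margulis' construction of expander graphs \cite{Mar73} needs an infinite group that has both property (T) and many finite quotients. Quantum expanders \cite{Has07,Har08} are the analogous objects among quantum channels. Brannan, Culf and Vernooij \cite{BCV25} proved that they arise from any infinite discrete quantum group $\hat\G$ which has property (T) and is \emph{residually finite}, meaning that the finite-dimensional $*$-representations of $\cO(\G)$ separate points.

The difficulty, as they point out, is to find such quantum groups. The residually finite examples known so far are built from groups, by twisting or by a bicrossed product \cite{Fim10,FMP17,BBCY20}. The natural channels of a bicrossed product are even mixed unitary \cite[Section 4]{BCV25}. There are property (T) quantum groups of a different nature: those of Vaes and Valvekens \cite{VV19}, those of Rollier and Vaes \cite{RV24}, and the dual of the quantum automorphism group of the Higman--Sims graph. To our knowledge none of these has been shown to be residually finite (see \cite[Section 6]{BCV25}). Our main result supplies the missing example.

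\begin{theoremA}
Let $q=\sqrt2-1$. There is a compact quantum group $\G\subset U_7^+$ such that:
\begin{enumerate}
\item[(i)] $\G$ has the fusion rules of $SU(3)$, and its projective version $P\G$ is monoidally equivalent to $PSU_q(3)$;
\item[(ii)] $\hat\G$ has property (T);
\item[(iii)] $\hat\G$ is residually finite. In fact $\cO(\G)$ has an inner faithful $*$-representation on $\C^7$.
\end{enumerate}
\end{theoremA}

By (i), the only proper non-trivial quantum subgroup of $\hat\G$ is the dual of $P\G$. In particular $\hat\G$ contains no non-trivial discrete group, and no dual of a non-trivial compact group.

The proof gives a concrete family of irreducible representations, and hence explicit expanders. Below, $u$ is the fundamental representation of $\G$, and $\cH_\mu$ is the space of the irreducible representation of highest weight $\mu$. For instance, the symmetric powers of $u$ have dimensions $7,42,246,1435,\dots$.

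\begin{theoremB}
Each $\cH_\mu$ carries an irreducible $*$-representation $\rho_\mu$ of $\cO(\G)$, and the normalised traces of the $\rho_\mu$ converge to the Haar state as $\mu\to\infty$. For $\mu\neq0$, the bistochastic channels
\[
\Phi_\mu(y)=\frac17\sum_{i,j=1}^7\rho_\mu(u_{ij})\,y\,\rho_\mu(u_{ij})^*
\]
have degree at most $49$ and quantum edge expansion at least $(3-\sqrt2)/7$. There is a $\delta>0$ such that all but finitely many of them have diamond distance at least $\delta$ from every mixed unitary channel.
\end{theoremB}

Popa and Vaes \cite{PV15}, using work of Arano \cite{Ara18}, showed that the standard invariant of $SU_q(3)$ has property (T). Theorem A realises it by a finite-dimensional commuting square.

\begin{corollaryC}
The hyperfinite II$_1$ factor has an irreducible subfactor of index $49$, arising from a commuting square of matrix algebras, whose standard invariant is that of the fundamental representation of $SU_q(3)$, $q=\sqrt2-1$.
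\end{corollaryC}

We start from the finite pentagon relation of Radchenko and Wheeler \cite{RW26}. From it we build matrices $R(a)$, indexed by a finite abelian group, that satisfy the Yang--Baxter equation. The matrix $R(0)$ is a self-adjoint Hecke symmetry and defines $\G$. This step produces a dimension-preserving fibre functor of the kind asked for in \cite{VV19}. The key point is that the other $R(a)$ are unitary, so that the Yang--Baxter equation makes them $*$-representations of $\cO(\G)$. We show that one of them does not factor through a finite quantum group, and that this forces it to be inner faithful.

Several ideas are borrowed. Appleby, Flammia and Kopp \cite{AFK26}, following \cite{RW26}, sum the pentagon relation over a subgroup to prove their twisted convolution identity. Our quadratic relation for $R(0)$ is a form of that identity, with the same proof. Solving the Yang--Baxter equation by functions of Weyl operators goes back at least to \cite{GJ89,FV93}. Section \ref{sec:subgroups} follows the plan of Margulis' normal subgroup theorem \cite{Mar91} and uses Izumi's harmonic elements \cite{Izu02}.

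We work with a family of parameters which covers $SU(n)$ for every odd $n\ge3$. Each member needs one arithmetic input, which is predicted by Stark's conjecture. For Theorem A the required case of that conjecture is a classical theorem, so the three results above are unconditional.

Section \ref{sec:background} collects background and verifies the arithmetic input. Section \ref{sec:YB} solves the Yang--Baxter equation, and Section \ref{sec:group} constructs $\G$ and its matrix models. Sections \ref{sec:subgroups} and \ref{sec:RF} prove Theorem A. Section \ref{sec:expanders} gives the applications, and Section \ref{sec:discussion} lists what remains open.

\section{Background}\label{sec:background}

\subsection{Quantum groups, Hopf images and expanders}

Our reference for compact quantum groups is \cite{NT13}. We write $h$ for the Haar state. For a finite-dimensional unitary representation $v$, we write $\cH_v$, $d_v$ and $\chi_v$ for its space, quantum dimension and character. The normalised trace on matrices is $\tr$, and $\|y\|_2^2=\tr(y^*y)$. The flip of two tensor factors is $\Sigma$.

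Let $G$ be of Kac type and let $\pi$ be a finite-dimensional $*$-representation of $\cO(G)$. We abbreviate $(\id\otimes\pi)(v)$ to $\pi(v)$. The \emph{Hopf image} of $\pi$ is the smallest closed quantum subgroup through which $\pi$ factors \cite{BB10}. Its algebra is the quotient of $\cO(G)$ by the joint kernel of all tensor products of $\pi$ and its conjugate. Its intertwiners from $v$ to $w$ are the operators $y$ with $(y\otimes1)\pi(v)=\pi(w)(y\otimes1)$. If the Hopf image is $G$, then $\pi$ is called \emph{inner faithful}, and $\hat G$ is residually finite.

A semisimple Hopf algebra over $\C$ has finite exponent \cite{EG99}. Consequently, if the Hopf image of $\pi$ is finite, then every matrix $\pi(v)$ has finite order.

As in \cite{BCV25}, the \emph{degree} of a bistochastic channel $\Phi$ is its Kraus rank. Its \emph{quantum edge expansion} $h_Q(\Phi)$ is the minimum of $\tr((1-p)\Phi(p))/\min\{\tr p,1-\tr p\}$ over projections $p\ne0,1$.

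\subsection{Kac forms of $PSU_q(n)$}

Let $0<q<1$, $n\ge3$ and $K=PSU(n)$, and put $[k]=(q^{-k}-q^k)/(q^{-1}-q)$. The irreducible modules $V_\lambda$ of $K_q$ are labelled by the dominant weights in the root lattice. We write $\lambda\to\infty$ when $\lambda$ leaves every finite set. Fix unit highest weight vectors $\xi_\lambda\in V_\lambda$. We use generators $e_i$, $f_i=e_i^*$ and $k_i$ of the quantised enveloping algebra, where $k_i$ acts on weight $\nu$ by $q^{(\nu,\alpha_i)/2}$ and
\[
\Delta(e_i)=e_i\otimes k_i+k_i^{-1}\otimes e_i .
\]
The Weyl formula $d_\lambda=q^{-2(\lambda,\rho)}\prod_{\alpha>0}(1-q^{2(\lambda+\rho,\alpha)})/(1-q^{2(\rho,\alpha)})$ gives a constant $c_1\geq1$ with
\begin{equation}\label{eq:weyl}
d_\lambda d_\mu\le c_1d_{\lambda+\mu}\qquad\text{for all }\lambda,\mu .
\end{equation}
Every finite-dimensional $*$-representation of $\cO(K_q)$ factors through the maximal torus, which is the largest Kac type subgroup \cite{Tom07}.

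A \emph{Kac form} of $K_q$ is a compact quantum group $G$ of Kac type together with a unitary monoidal equivalence $\Rep G\simeq\Rep K_q$. We denote its irreducible representations by $u^\lambda$, or simply $\lambda$. Note that $\dim\cH_\lambda=d_\lambda$.

\begin{proposition}\label{prop:known}
Let $G$ be a Kac form of $K_q$. Then $\hat G$ has property (T). Moreover, if $\pi$ is a $*$-representation of $\cO(G)$ without invariant vectors, then $\pi(\chi_\lambda)/d_\lambda\to0$ weakly as $\lambda\to\infty$.
\end{proposition}

\begin{proof}
The category $\Rep K_q$ has property (T), and in the Kac case this is equivalent to property (T) of $\hat G$ \cite{Ara18,PV15}. For a state $\phi$ on $\cO(G)$, the function $\lambda\mapsto\phi(\chi_\lambda)/d_\lambda$ is a completely positive multiplier of $\Rep G$ \cite{Bra12,PV15}. By \cite{ALW18}, every such multiplier of $\Rep K_q$ has a limit at infinity. So $\pi(\chi_\lambda)/d_\lambda$ has a weak limit $y$. The fusion rules give $\pi(\chi_\mu)y=d_\mu y$ for every $\mu$. Thus the range of $y$ consists of invariant vectors, and $y=0$.
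\end{proof}

\subsection{Finite quantum dilogarithms}

From now on $n\ge3$ is odd and $m\ge2$ is even and coprime to $n$. Define $q\in(0,1)$ and $d$ by
\[
q^{-1}-q=m,\qquad d=[n],\qquad\text{so that}\qquad q^{-n}-q^n=md .
\]
Then $d$ is an integer congruent to $n$ modulo $m^2$, so it is odd and coprime to $m$. Theorem A is the case $(n,m)=(3,2)$, where $d=7$.

The matrix $Q=\left(\begin{smallmatrix}m+1&-m\\1&-1\end{smallmatrix}\right)$ has eigenvalues $q^{-1}$ and $-q$. Hence $Q^2-1=mQ$ and $Q^{2n}-1=md\,Q^n$. Put
\[
\Lambda=\Z^2/\Z^2(Q^{2n}-1)=(\Z/md)^2,
\]
and let $\sigma$ be the automorphism $Q^2$ of $\Lambda$. By a non-degenerate quadratic form we mean an even function $\gamma:\Lambda\to\mathbb T$ for which $\ip xy=\gamma(x+y)/\gamma(x)\gamma(y)$ is a non-degenerate bicharacter.

\begin{theorem}[{\cite[Theorem 2 and Proposition 8]{RW26}}]\label{thm:RW}
There are a non-degenerate quadratic form $\gamma_0$ and a function $E_0:\Lambda\to\C^\times$, both $\sigma$-invariant, with the following properties. Put $E_0^\dagger(x)=E_0(-x)/\gamma_0(x)$. Then $E_0(0)=q^{-n}$, we have $E_0(x)E_0^\dagger(x)=1$ for $x\ne0$, and for $(y,w)\neq(0,0)$,
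\begin{equation}\label{eq:pentagon}
\frac1{md}\sum_{x\in\Lambda}E_0(x+y)E_0^\dagger(x)\ip xw_0=E_0(y)E_0(w)E_0^\dagger(y+w).
\end{equation}
\end{theorem}

In the notation of \cite{RW26}, $E_0=1/F^-$ and $E_0^\dagger=F^+$, for the matrix $Q^{2n}$. These are special values of Faddeev's modular quantum dilogarithm.

\begin{definition}\label{def:unitary}
The pair $(n,m)$ is \emph{unitary} if there is a field automorphism $\jmath$ of $\C$ with $\jmath(q)=-q^{-1}$ and $|\jmath(E_0(x))|=1$ for all $x\ne0$.
\end{definition}

The case we need lies in the range where Shintani \cite{Shi78} proved Stark's conjecture, up to a power, by passing to an imaginary quadratic field.

\begin{proposition}\label{prop:stark}
The pair $(3,2)$ is unitary.
\end{proposition}

\begin{proof}
Let $k=\Q(\sqrt2)\subset\mathbb R$, with its given real place $\infty_1$ and the other real place $\infty_2$. Its narrow class number is one, and its totally positive units are the powers of $\varepsilon=3+2\sqrt2$. Take any $\jmath$ with $\jmath(\sqrt2)=-\sqrt2$, and let $x\neq 0$. If $2x=0$, then $E_0(x)^2=\gamma_0(x)$ is a root of unity and we are done. So assume $2x\ne0$.

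The conjugation, periodicity and product formulas of \cite[Sections 2.1--2.2]{RW26} give $\overline{E_0(x)}=E_0(-x)^{-1}$, that is, $E_0(x)^2=\gamma_0(x)|E_0(x)|^2$. It therefore suffices to show that $\jmath(|E_0(x)|)$ has modulus one.

Here $Q^2$ is the matrix attached in \cite[Section 2.3]{RW26} to the lattice $\Z+\Z(2+\sqrt2)=\Z[\sqrt2]$. The element $x$ corresponds to a point of $\frac1{14}\Z[\sqrt2]/\Z[\sqrt2]$. Its denominator $\mathfrak f$ divides $14$ but not $2$, so $\varepsilon$ has order $3$ modulo $\mathfrak f$. By the Shintani--Yamamoto formula recalled there, $|E_0(x)|^{-1}$ is the invariant $X_1(\mathfrak C)$ of a narrow ray class $\mathfrak C\in\mathrm{Cl}^+(\mathfrak f)$. Explicitly,
\begin{equation}\label{eq:Lvalues}
\log|E_0(x)|=\frac{2}{|\mathrm{Cl}^+(\mathfrak f)|}\sum_\psi\overline{\psi(\mathfrak C)}\,L_{\mathfrak f}'(0,\psi),
\end{equation}
where $\psi$ runs over the characters of $\mathrm{Cl}^+(\mathfrak f)$ that are even at $\infty_1$ and odd at $\infty_2$.

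We claim that Stark's principal conjecture holds for each such $\psi$. We have
\[
\mathrm{Cl}^+(14)=(\Z[\sqrt2]/14)^\times/\langle\varepsilon\rangle=(\{\pm1\}\times\mathbb F_7^\times\times\mathbb F_7^\times)/\langle(1,2,4)\rangle ,
\]
and the conjugation $z\mapsto z'$ of $k$ swaps the last two factors. So $z/z'$ has the form $(1,t,t^{-1})$. This class is trivial if the norm of $z$ is a square modulo $7$. Otherwise it is the class of the residue $-1$, on which $\psi$ takes the value $-1$. Hence $\psi/\psi'$ is the quadratic character of $\Q(\sqrt{-7})$ composed with the norm. The irreducible representation $\mathrm{Ind}_k^{\Q}\psi$ is thus invariant under twisting by that quadratic character, so it is induced from a character of $\Q(\sqrt{-7})$. Stark's principal conjecture is invariant under induction, and it holds for abelian characters of imaginary quadratic fields \cite{Sta80}, \cite[Chapters I and IV]{Tat84}. This proves the claim.

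Let $L\subset\C$ be the narrow ray class field modulo $\mathfrak f$. Consider the units of $L$ that are fixed by complex conjugation at $\infty_1$ and inverted by complex conjugation at $\infty_2$. Choose such a unit $\eta$ whose Galois conjugates over $k$ generate a subgroup of finite index among them. For our characters the conjecture says that
\[
L'_{\mathfrak f}(0,\psi)=a(\psi)\sum_{g\in\mathrm{Gal}(L/k)}\psi(g)\log|g\eta|,
\]
where $a(\psi)$ is algebraic and depends Galois-equivariantly on $\psi$ \cite[Chapter III]{Tat84}. By \eqref{eq:Lvalues}, $\log|E_0(x)|$ is then a rational combination of the numbers $\log|g\eta|$. Each $g\eta$ is real, so a positive power of $|E_0(x)|$ is a product of integer powers of the $g\eta$. Each $\jmath(g\eta)$ has modulus one, because $\jmath|_L$ lies over $\infty_2$.
\end{proof}

\section{A unitary solution of the Yang--Baxter equation}\label{sec:YB}

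For the rest of the paper $(n,m)$ is a unitary pair. Put $E=\jmath\circ E_0$ and $\gamma=\jmath\circ\gamma_0$, with bicharacter $\ip\cdot\cdot$. Then
\begin{equation}\label{eq:E}
E(0)=-q^n,\qquad |E(x)|=1\ \ (x\ne0),\qquad \overline{E(x)}=E(-x)/\gamma(x).
\end{equation}

\subsection{Weyl operators}

We have an orthogonal decomposition $\Lambda=A\oplus C$ with $A=(\Z/d)^2$ and $C=(\Z/m)^2$. The map $\sigma-1=mQ$ is zero on $C$ and invertible on $A$.

On $A$, the matrix $Q^n$ is an involution of determinant $-1$. Its two eigenspaces give coordinates $g=(g_1,g_2)$ in which $\sigma g=(sg_1,s^{-1}g_2)$ for some $s\in\Z/d$ with $s^n=1$. Both $s-1$ and $s+1$ are units, the latter because $n$ and $d$ are odd. Invariance under $\sigma$ therefore makes both axes isotropic. So there is a primitive $d$th root of unity $\omega$ with
\[
\ip gh=\omega^{(1-s)(g_1h_2+g_2h_1)},\qquad\gamma(g)=\omega^{(1-s)g_1g_2}\qquad(g,h\in A).
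\]
Write $g'=(1-\sigma)^{-1}g$, and define the bicharacter
\[
B(g,h)=\omega^{g_1h_2-sg_2h_1}=\ip{g'}h=\ip g{-\sigma h'} .
\]
It satisfies $B(g,g)=\gamma(g)$.

Let $\cH=\C^d$, with shift and clock operators $X,Z$ of order $d$ such that $XZ=\omega ZX$. Put
\[
L(g)=Z^{g_2}X^{g_1},\qquad \tilde L(g)=X^{-sg_1}Z^{-g_2},\qquad W(g)=L(g)\otimes \tilde L(g).
\]
A subscript $i$ on $W$ or $R$ means that it acts on the factors $i$ and $i+1$ of a tensor power of $\cH$. The relation $XZ=\omega ZX$ gives
\begin{equation}\label{eq:W}
W(g)W(h)=B(g,h)W(g+h),\qquad W_1(g)W_2(h)=B(h,g)W_2(h)W_1(g).
\end{equation}

\subsection{The matrices $R(a)$}

For $a\in C$ define
\[
R(a)=-\frac1d\sum_{g\in A}E(a+g)W(g),\qquad R=R(0).
\]

\begin{theorem}\label{thm:YB}
For $a,b\in C$ we have $R(a)^*=\overline{\gamma(a)}R(-a)$ and
\begin{equation}\label{eq:YB}
R_1(a)R_2(a+b)R_1(b)=R_2(b)R_1(a+b)R_2(a).
\end{equation}
If $a\ne0$, then $R(a)$ is unitary. The matrix $R$ is self-adjoint, and $(R-q)(R+q^{-1})=0$.
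\end{theorem}

\begin{proof}
Let $b\in C$, $y\in\Lambda$ and $w\in A$. Apply $\jmath$ to \eqref{eq:pentagon} at $(y,w+c)$, multiply by $\overline{\ip bc}$ and sum over $c\in C$. This gives
\begin{multline}\label{eq:coset}
\frac md\sum_{k\in A}E(b+k+y)\overline{E(b+k)}\ip kw\\
=E(y)\sum_{c\in C}\overline{\ip bc}\,E(w+c)\overline{E(w+c+y)}+c_0\,\delta_{y,0}\delta_{w,0},
\end{multline}
where $c_0$ is the defect of the pentagon relation at $(0,0)$. It does not depend on $b$.

The formula for $R(a)^*$ follows from \eqref{eq:E} and $W(g)^*=\gamma(g)W(-g)$. By \eqref{eq:W}, the coefficient of $W(h)$ in $R(a)R(a)^*$ is
\[
\frac1{d^2}\sum_{k\in A}E(a+k+h)\overline{E(a+k)}\ip k{-h'} .
\]
For $h\ne0$, use \eqref{eq:coset} with $y=h$ and $w=-h'$. Then $w+c+y=\sigma(w+c)\neq0$, so each product $E(w+c)\overline{E(w+c+y)}$ equals $1$. The coefficient is therefore $\frac md\delta_{a,0}E(h)$. For $h=0$ it is $1+\delta_{a,0}(q^{2n}-1)/d^2=1+\frac md\delta_{a,0}E(0)$. Hence
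\[
R(a)R(a)^*=1-m\,\delta_{a,0}R ,
\]
which proves the last two assertions.

For \eqref{eq:YB} we compare the coefficients of $W_1(g)W_2(h)$. By \eqref{eq:W},
\begin{align*}
W_1(g+k)W_2(h)W_1(-k)&=\overline{\gamma(k)}\,\ip k{h'-g'}\,W_1(g)W_2(h),\\
W_2(-k)W_1(g)W_2(h+k)&=\overline{\gamma(k)}\,\ip k{\sigma(h'-g')}\,W_1(g)W_2(h).
\end{align*}
Also $E(b-k)\overline{\gamma(k)}=\gamma(b)\overline{E(-b+k)}$. Up to the common factor $-\gamma(b)/d^3$, the two coefficients are thus
\begin{gather*}
E(a+b+h)\sum_{k\in A}E(a+g+k)\overline{E(-b+k)}\ip k{h'-g'},\\
E(a+b+g)\sum_{k\in A}E(a+h+k)\overline{E(-b+k)}\ip k{\sigma(h'-g')}.
\end{gather*}
Apply \eqref{eq:coset} with $-b$ in place of $b$, taking $y=a+b+g$ in the first sum and $y=a+b+h$ in the second. In both cases the defect occurs exactly when $a+b=0$ and $g=h=0$, and it contributes the same amount. Since
\[
(h'-g')+g=h'-\sigma g'=\sigma(h'-g')+h,
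\]
the main terms are both of the form
\[
\frac dmE(a+b+g)E(a+b+h)\sum_{c\in C}\ip bc\,E(w+c)\overline{E(h'-\sigma g'+c+a+b)},
\]
with $w=h'-g'$ and $w=\sigma(h'-g')$ respectively. They agree because $E$ is $\sigma$-invariant and $\sigma c=c$.
\end{proof}

\section{The quantum group and its matrix models}\label{sec:group}

By Theorem \ref{thm:YB}, the $R_i$ define a $*$-representation of the Hecke algebra on $\cH^{\otimes k}$. Let $p_k$ be the projection onto their joint $(-q^{-1})$-eigenspace. These antisymmetrisers satisfy the usual recursion
\[
[k+1]\,p_{k+1}=(p_k\otimes1)(q^k-[k]R_k)(p_k\otimes1).
\]
Since $(\id\otimes\Tr)(R)=-E(0)=q^n$ and $q^k[n]-q^n[k]=[n-k]$, we get
\begin{equation}\label{eq:partial}
(\id\otimes\Tr)(p_{k+1})=\frac{[n-k]}{[k+1]}\,p_k .
\end{equation}
So $p_{n+1}=0$ and $p_n$ has rank one. Fix a unit vector $T\in\cH^{\otimes n}$ in the range of $p_n$.

\begin{lemma}\label{lem:scalar}
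The operator $X\otimes X$ commutes with every $R(a)$, and $X^{\otimes n}T=T$. For each $a\in C$, the operator $(1\otimes T^*)R_1(a)\cdots R_n(a)(T\otimes1)$ on $\cH$ is a scalar.
\end{lemma}

\begin{proof}
The operators $X^{\otimes k}$ and $Z_{(k)}=Z\otimes Z^{s^{-1}}\otimes\dots\otimes Z^{s^{1-k}}$ commute with all $W_i(g)$. So $T$ is an eigenvector of $X^{\otimes n}$ and of $Z_{(n)}$.

Let $Y$ be a unitary with $YXY^*=X^s$ and $YZY^*=Z^{s^{-1}}$. Conjugation by $Y\otimes Y$ sends $W(g)$ to $W(\sigma g)$ and so fixes $R$. Thus $T$ is also an eigenvector of $Y^{\otimes n}$. It follows that the two eigenvalues above are $d$th roots of unity equal to their own $s$th powers. Hence both are $1$.

Since $s^n=1$, we have $Z_{(n+1)}=Z_{(n)}\otimes Z=Z\otimes Z_{(n)}^{s^{-1}}$. The operator in the statement therefore commutes with $Z$. It commutes with $X$ for the same reason, so it is a scalar.
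\end{proof}

Let $\cO(\G)$ be the universal $*$-algebra generated by the entries of a unitary $d\times d$ matrix $u$ such that $u^{\otimes2}$ commutes with $R$ and $u^{\otimes n}$ fixes $T$. The coefficients of $u\otimes\bar u$ generate the subalgebra $\cO(P\G)$.

\begin{proposition}\label{prop:G}
This defines a compact quantum group $\G$ of Kac type with the fusion rules of $SU(n)$. Its projective version $P\G$ is a Kac form of $PSU_q(n)$, and $\hat\G$ has property (T).
\end{proposition}

\begin{proof}
Let $V$ be the defining representation of $U_q(n)$ and let $D\subset V^{\otimes n}$ be the quantum determinant. By Schur--Weyl duality \cite{Jim86}, $\mathrm{End}(V^{\otimes k})$ is the Hecke algebra modulo the ideal generated by the antisymmetriser on $n+1$ strands. So $R$ defines a unitary tensor functor $F$ on the polynomial representations of $U_q(n)$, with $F(V)=\cH$ and $F(D)=\C T$.

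The flip $D\otimes V\to V\otimes D$ is an intertwiner, and it is proportional to the braiding. By Lemma \ref{lem:scalar} with $a=0$, the functor $F$ sends it to $\tau\Sigma$ for a scalar $\tau$ of modulus one. For $M$ polynomial of degree $j$, the flip $D\otimes M\to M\otimes D$ is then sent to $\tau^j\Sigma$. Taking $M=D$ shows that $\tau^n=1$.

Every representation of $U_q(n)$ has the form $M\otimes D^{-k}$ with $M$ polynomial. Put $F(M\otimes D^{-k})=F(M)$, using $T$ to identify $F(M\otimes D)$ with $F(M)$. For $M'$ of degree $j$, define the tensor structure
\[
F(M\otimes D^{-k})\otimes F(M'\otimes D^{-l})\longrightarrow F(M\otimes M'\otimes D^{-k-l})
\]
to be $\tau^{-kj}$ times that of $F(M)\otimes F(M')$. By the previous paragraph this does not depend on the choice of $k$ and $l$. It is natural, associative and unitary.

Tannaka--Krein duality now gives a compact quantum group $\tilde\G$ monoidally equivalent to $U_q(n)$. It is of Kac type because $\dim\cH=[n]$. The algebra $\cO(\tilde\G)$ is $\Z$-graded, and its degree zero part is the algebra of a Kac form of $PSU_q(n)$. The group-like element $D$ has degree $n$. It is central, since $\tau\Sigma$ is an intertwiner. Hence $\cO(\tilde\G)/(D-1)$ is, as a coalgebra, the sum of the parts of degrees $0,\dots,n-1$. It has the fusion rules of $SU(n)$ and the same degree zero part.

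This quotient is $\cO(\G)$. Indeed, let $U$ be a unitary matrix satisfying the two relations. Its tensor powers give unitaries $U_M$ for all polynomial $M$. The family $U_{M\otimes D^{-k}}=U_M$ is natural and multiplicative, so it defines a $*$-homomorphism on the quotient.

Finally, $\Rep P\G$ has property (T) and has finite index in $\Rep\G$. So $\hat\G$ has property (T) by \cite[Propositions 5.7 and 6.3]{PV15} and \cite{Ara18}.
\end{proof}

\begin{proposition}\label{prop:models}
For every $a\in C\setminus\{0\}$ there are $\theta_a\in\mathbb T$ and a $*$-representation $\pi_a$ of $\cO(\G)$ on $\cH$ with $\pi_a(u)=\theta_a\Sigma R(a)$.
\end{proposition}

\begin{proof}
The matrix $U=\Sigma R(a)$ is unitary, and
\[
R_1(a)\cdots R_k(a)=\Sigma_{12}\cdots\Sigma_{k,k+1}\;U_{1,k+1}\cdots U_{k,k+1}.
\]
For $k=2$, this turns \eqref{eq:YB} with $b=0$ into the statement that $U_{13}U_{23}$ commutes with $R\otimes1$. Hence $U_{1,n+1}\cdots U_{n,n+1}$ preserves $\C T\otimes\cH$. By Lemma \ref{lem:scalar} it acts there as a scalar. Choose $\theta_a$ so that $\theta_a^{-n}$ is this scalar.
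\end{proof}

\section{Quantum subgroups}\label{sec:subgroups}

To identify the Hopf images of the $\pi_a$ we need the following dichotomy.

\begin{proposition}\label{prop:NST}
Every proper closed quantum subgroup of $\G$ is finite.
\end{proposition}

In this section $G=P\G$, and all weights lie in the root lattice.

\subsection{The adjoint representation}

Since $G$ is of Kac type, $\Ad(a)c=a_{(1)}cS(a_{(2)})$ defines a $*$-representation of $\cO(G)$ on $L^2(G)$.

\begin{lemma}\label{lem:ICC}
The only invariant vectors of $\Ad$ are the constants.
\end{lemma}

\begin{proof}
Suppose that $z\perp1$ is a non-zero invariant vector. The functional $\phi(c)=h(z^*c)$ is $\Ad$-invariant, hence tracial. The operator $J=(\id\otimes\phi)\Delta$ preserves each coefficient space, and its Hilbert--Schmidt norm on $L^2(G)$ is $\|z\|_2$. It satisfies $\Delta J=(\id\otimes J)\Delta$. It also commutes with $\Ad$, because $\phi$ is tracial and $S^2=\id$.

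Let $M$ be an eigenspace of $J^*J$ for a non-zero eigenvalue. It is a finite-dimensional $\Ad$-invariant subspace of $\cO(G)$, orthogonal to $1$, with $\Delta(M)\subset\cO(G)\otimes M$. The coaction $c\mapsto c_{(2)}\otimes S(c_{(1)})$ makes $M$ a unitary representation of $G$ without fixed vectors. The unitaries $\Sigma\circ\Ad(v):\cH_v\otimes M\to M\otimes\cH_v$ are intertwiners, and they are natural and multiplicative in $v$.

Transport $M$ and these unitaries to $\Rep K_q$. We obtain a module $V_M$ and unitary intertwiners $b_\lambda:V_\lambda\otimes V_M\to V_M\otimes V_\lambda$. The operators $\Sigma b_\lambda$ define a $*$-representation of $\cO(K_q)$ on $V_M$, which factors through the torus. So $b_\lambda(\xi_\lambda\otimes\eta)=t_\lambda\eta\otimes\xi_\lambda$ for a unitary $t_\lambda$ on $V_M$. As $b_\lambda$ commutes with $e_i$, we get
\[
q^{-(\lambda,\alpha_i)/2}\,t_\lambda e_i=q^{(\lambda,\alpha_i)/2}\,e_it_\lambda .
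\]
Taking norms for a regular $\lambda$ shows that every $e_i$ vanishes on $V_M$. Thus $M$ is a non-zero trivial representation, a contradiction.
\end{proof}

\subsection{Harmonic elements}

We view $x\in\ell^\infty(\hat G)$ as a bounded family of operators $x_v\in B(\cH_v)$ that commutes with all intertwiners. For a closed quantum subgroup $\HH\subset G$, the subalgebra $\ell^\infty(\hat\HH)$ consists of the families that commute with all $\HH$-intertwiners. Put
\[
(P_wx)_v=(\id\otimes\tr)(x_{v\otimes w}).
\]
We call $x$ \emph{harmonic} if $P_wx=x$ for all $w$. In that case
\begin{equation}\label{eq:martingale}
\|x_{v\otimes w}-x_v\otimes1\|_2^2=\|x_{v\otimes w}\|_2^2-\|x_v\|_2^2 .
\end{equation}
We call $x$ \emph{slowly varying} if $\|x_{\lambda\otimes\mu}-x_\lambda\otimes1\|_2\to0$ as $\lambda\to\infty$, for every $\mu$.

The quantum group $G$ acts on $B(\cH_v)=\cH_{v\otimes\bar v}$ by $y\mapsto v(y\otimes1)v^*$. The isotypic component of $y$ of type $\beta$ is
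\[
y^\beta=d_\beta(\id\otimes h)\big(v(y\otimes1)v^*(1\otimes\chi_\beta^*)\big),\qquad\|y^\beta\|\le d_\beta^2\|y\| .
\]
These components are mutually orthogonal. For a finite set $F$ of weights, put $y^F=\sum_{\beta\in F}y^\beta$. The maps $y\mapsto y\otimes1$ and $\id\otimes\tr$ are equivariant, so $x^F=(x_v^F)_v$ is harmonic whenever $x$ is.

\begin{lemma}\label{lem:slow}
If $\HH\ne G$, then every harmonic $x\in\ell^\infty(\hat\HH)$ is slowly varying.
\end{lemma}

\begin{proof}
We first approximate $x$ by the $x^F$. Put $N(x)=\sup_v\|x_v\|_2$. By \eqref{eq:martingale} and the commutativity of the fusion rules, $\|x_{v\otimes w}\|_2$ dominates both $\|x_v\|_2$ and $\|x_w\|_2$. So the suprema for two harmonic elements can be approached with the same $v$. This gives $N(x)^2=N(x^F)^2+N(x-x^F)^2$. Since $N(x^F)\to N(x)$ as $F$ grows, $N(x-x^F)\to0$.

As $\HH\ne G$, some irreducible $\kappa\ne0$ has an $\HH$-fixed unit vector. Let $p$ be the projection onto this vector, and put
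\[
b=1-d_\kappa p,\qquad D_\lambda=x_{\lambda\otimes\kappa}-x_\lambda\otimes1 .
\]
Then $\tr b=0$. Since $x$ commutes with $\HH$-intertwiners, $D_\lambda(1\otimes p)=0$. Therefore
\begin{equation}\label{eq:D}
\|D_\lambda\|_2^2=\tr\big(D_\lambda^*D_\lambda(1\otimes b)\big).
\end{equation}

Let $c=(\tr\otimes\id)\big((b\otimes1)u^\kappa(b\otimes1)u^{\kappa*}\big)$. Then $h(c)=(\tr b)^2=0$. In $B(\cH_\lambda\otimes\cH_\kappa)$ we have
\[
\|(1\otimes b)^\beta\|_2^2=\tr\big((1\otimes b)(1\otimes b)^\beta\big)=\frac{d_\beta}{d_\lambda}\,h\big((\Ad(\chi_\lambda)c)\,\chi_\beta^*\big).
\]
For fixed $\beta$ this tends to $0$ as $\lambda\to\infty$, by Proposition \ref{prop:known} and Lemma \ref{lem:ICC}.

For fixed $F$, the operators $(D_\lambda^F)^*D_\lambda^F$ are uniformly bounded, and their isotypic types lie in a finite set that does not depend on $\lambda$. So the right side of \eqref{eq:D} tends to $0$ if $D_\lambda$ is replaced by $D_\lambda^F$. Since $\|D_\lambda-D_\lambda^F\|_2\le N(x-x^F)$ for all $\lambda$, we conclude that $\|D_\lambda\|_2\to0$.

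The irreducible components of $\lambda\otimes\kappa^{\otimes j}$ tend to infinity with $\lambda$. By telescoping, $\|x_{\lambda\otimes\kappa^{\otimes j}}-x_\lambda\otimes1\|_2\to0$ for every $j$. Every $\mu$ occurs in some $\kappa^{\otimes j}$, because $PSU(n)$ is simple. This proves the lemma.
\end{proof}

\begin{lemma}\label{lem:scalarharmonic}
Every slowly varying harmonic $x\in\ell^\infty(\hat G)$ is a scalar.
\end{lemma}

\begin{proof}
Fix $\beta\ne0$. We show that $x^\beta=0$. Let $(\eta_j)$ be an orthonormal basis of $\cH_\beta$. The corresponding matrix units $m_{jk}\in\ell^\infty(\hat G)$ act on each $B(\cH_v)=\cH_{v\otimes\bar v}$. For fixed $k$, define
\[
\Psi_v:\cH_\beta\otimes\cH_v\to\cH_v,\qquad\Psi_v(\eta_j\otimes\eta)=(m_{jk}\cdot x_v)\eta .
\]
These are intertwiners, natural in $v$, and $M=\sup_\lambda\|\Psi_\lambda\|$ is finite. It suffices to prove that $M=0$.

Put $\Theta=\Psi_{\lambda\otimes\mu}-\Psi_\lambda\otimes1$ and $\delta(\lambda,\mu)^2=c_1\tr(\Theta\Theta^*)$. Each $m_{jk}\cdot x$ is harmonic and slowly varying, and $\Psi_\lambda\Psi_\lambda^*$ is a scalar. Hence, by \eqref{eq:martingale},
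\begin{equation}\label{eq:delta}
\delta(\lambda,\mu)^2\le c_1(M^2-\|\Psi_\lambda\|^2),\qquad\lim_{\lambda\to\infty}\delta(\lambda,\mu)=0 .
\end{equation}
On intertwiners, $\tr$ is the normalised categorical trace. So we may now regard the $\Psi_v$ as morphisms in $\Rep K_q$.

Let $\iota_{\lambda,\mu}:V_{\lambda+\mu}\to V_\lambda\otimes V_\mu$ be the isometric intertwiner with $\xi_{\lambda+\mu}\mapsto\xi_\lambda\otimes\xi_\mu$. Put
\[
y_\lambda=\Psi_\lambda^*\xi_\lambda\in V_\beta\otimes V_\lambda,\qquad w_\lambda=(1\otimes\xi_\lambda^*)y_\lambda\in V_\beta .
\]
Then $\|y_\lambda\|=\|\Psi_\lambda\|$, and $w_\lambda$ has weight zero. By \eqref{eq:weyl}, the scalar $\iota_{\lambda,\mu}^*\Theta\Theta^*\iota_{\lambda,\mu}$ is at most $\delta(\lambda,\mu)^2$. Evaluating $\Theta^*$ at $\xi_\lambda\otimes\xi_\mu$, we obtain
\begin{equation}\label{eq:hw}
\|w_{\lambda+\mu}-w_\lambda\|\le\|(1\otimes\iota_{\lambda,\mu})y_{\lambda+\mu}-y_\lambda\otimes\xi_\mu\|\le\delta(\lambda,\mu).
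\end{equation}
Let $\epsilon>0$. By \eqref{eq:delta} we can fix $\lambda$ such that $\|y_\lambda\|\ge M-\epsilon$ and $\delta(\lambda,\mu)\le\epsilon$ for all $\mu$. We bound $\|w_\lambda\|$ from below and from above.

Let $\eta\in V_\lambda$ have weight $\lambda-\nu$, and let $f$ be a monomial in the $f_i$ of weight $-\nu$. The formula for the coproduct gives
\[
\ip{\eta\otimes\xi_\mu}{f(\xi_\lambda\otimes\xi_\mu)}=q^{(\mu,\nu)/2}\ip\eta{f\xi_\lambda}=q^{(\mu,\nu)}\ip{\xi_\mu\otimes\eta}{f(\xi_\mu\otimes\xi_\lambda)} .
\]
Thus $\iota_{\lambda,\mu}^*(\eta\otimes\xi_\mu)=q^{(\mu,\nu)}\iota_{\mu,\lambda}^*(\xi_\mu\otimes\eta)$. It follows that $\|(1\otimes\iota_{\lambda,\mu}^*)(y_\lambda\otimes\xi_\mu)\|\to\|w_\lambda\|$ as $\min_i(\mu,\alpha_i)\to\infty$. By \eqref{eq:hw}, the vector $y_\lambda\otimes\xi_\mu$ is within $\epsilon$ of the range of $1\otimes\iota_{\lambda,\mu}$. Therefore
\[
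\|w_\lambda\|\ge M-2\epsilon .
\]

Next fix $i$. Since $n\ge3$, we can let $\mu\to\infty$ along the wall $(\mu,\alpha_i)=0$. There $f_i\xi_\mu=0$, so applying $1\otimes\xi_\mu^*$ to the identity $\Delta(e_i)y_\mu=0$ gives $e_iw_\mu=0$. By \eqref{eq:hw} and \eqref{eq:delta},
\[
\|w_\lambda-w_\mu\|\le\delta(\lambda,\mu)+\delta(\mu,\lambda)\le\epsilon+o(1).
\]
So $\|e_iw_\lambda\|\le\epsilon\|e_i|_{V_\beta}\|$ for every $i$. As $\beta\ne0$, the $e_i$ have no common kernel in the zero weight space of $V_\beta$. Hence $\|w_\lambda\|\le c_\beta\epsilon$, with $c_\beta$ depending only on $\beta$. Letting $\epsilon\to0$ gives $M=0$.

We have shown that every $x_\lambda$ is invariant, hence a scalar. Finally, harmonicity gives $x_\lambda=\tr(x_{\lambda\otimes\mu})=\tr(x_{\mu\otimes\lambda})=x_\mu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:NST}]
First let $\HH$ be a proper closed quantum subgroup of $G$. The $P_w$ form a commutative semigroup of normal unital completely positive maps on $\ell^\infty(\hat\HH)$. By the Markov--Kakutani theorem, their point-weak$^*$ closed convex hull contains a map $P$ with $P_wP=P$ for all $w$. By Lemmas \ref{lem:slow} and \ref{lem:scalarharmonic}, $P$ takes scalar values. Like each $P_w$, it commutes with the maps $(\phi\otimes\id)\hat\Delta$ for $\phi$ normal. So $P$ is an invariant mean.

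By \cite{Tom06}, the regular representation of $\hat\HH$ then has almost invariant vectors. It is also a representation of $\hat G$, so by property (T) it has an invariant vector. Hence $\HH$ is finite.

Now let $\HH\subset\G$, and let $P\HH\subset G$ be its image. If $P\HH=G$, then each irreducible representation $v$ of $\G$ stays irreducible on $\HH$, because $v\otimes\bar v$ is a representation of $G$. The non-trivial ones have dimension greater than one, so they have no $\HH$-fixed vectors. This forces $\HH=\G$. Otherwise $P\HH$ is finite. Then so is $\HH$, since $\cO(\G)$ is a finitely generated module over $\cO(G)$.
\end{proof}

\section{Residual finiteness}\label{sec:RF}

It remains to exclude that all the $\pi_a$ have finite Hopf image. Call $a\in C\setminus\{0\}$ \emph{cyclotomic} if all the ratios $E(a+g)/E(a+h)$, for $g,h\in A$, lie in a cyclotomic field. By \eqref{eq:E}, $a$ is cyclotomic if and only if $-a$ is.

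\begin{lemma}\label{lem:cyc}
If $\pi_a$ has finite Hopf image, then $a$ is cyclotomic.
\end{lemma}

\begin{proof}
Put $U=\pi_a(u)$. By Lemma \ref{lem:scalar}, $u\mapsto X^j$ defines a character $\epsilon_j$ of $\cO(\G)$, and $U$ commutes with $X\otimes X$. The latter fact makes the tensor products $\pi_a\otimes\epsilon_j$ and $\epsilon_j\otimes\pi_a$ equivalent. So tensor products of $\pi_a\otimes\epsilon_j$ and its conjugate have only finitely many irreducible constituents. Thus its Hopf image is finite, and $U(X^j\otimes1)$ has finite order.

This matrix commutes with $X\otimes X$, so $U(X^j\otimes X^k)$ has finite order for all $j,k$. Its trace is therefore cyclotomic. Given $g_1$ and $k$, take $j=(s-1)g_1-k$. Then
\[
\Tr\big(U(X^j\otimes X^k)\big)=-\frac{\theta_a}d\sum_{h\in A}E(a+h)\Tr\big(L(h)X^j\tilde L(h)X^k\big)=-\theta_a\sum_{g_2\in\Z/d}E\big(a+(g_1,g_2)\big)\,\omega^{kg_2}.
\]
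By Fourier inversion, $\theta_aE(a+g)$ lies in a cyclotomic field for every $g\in A$.
\end{proof}

\begin{lemma}\label{lem:noncyc}
Some $a\in C\setminus\{0\}$ is not cyclotomic.
\end{lemma}

\begin{proof}
Suppose that all of them are. Every Galois conjugate of a cyclotomic number of modulus one has modulus one. So the original function $E_0$ has constant modulus on each coset $c+A$ with $c\ne0$.

Choose $b\in C$ of order two. Since $|E_0(h)E_0(-h)|=1$ for $h\neq0$, we can choose $h\in A\setminus\{0\}$ with $|E_0(h)|\le1$. Put $z(k)=E_0(b+k+h)/E_0(b+k)$, which has modulus one. Applying $\jmath^{-1}$ to \eqref{eq:coset} with $y=h$ and $w=0$ gives
\[
\frac md\sum_{k\in A}z(k)=q^{-n}+E_0(h)\sum_{c\ne0}\ip bc_0\,\frac{E_0(c)}{E_0(c+h)} .
\]
The right side has modulus at least $q^{-n}-(m^2-1)>md-m^2$.

On the other hand, $b=-b$ and $E_0(x)E_0(-x)=\gamma_0(x)$ give $z(k)=\gamma_0(h)\ip kh_0\,z(-k-h)$. By the Cauchy--Schwarz inequality,
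\[
\Big|\sum_{k\in A}z(k)\Big|\le\frac12\sum_{k\in A}\big|1+\gamma_0(h)\ip kh_0\big|\le\frac{d^2}{\sqrt2}.
\]
Hence $(1-1/\sqrt2)\,d<m$. This is false, because $d\ge[3]=m^2+3\ge\frac72m$ and $\frac72(1-1/\sqrt2)>1$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $(n,m)$ be a unitary pair. There is an $a\in C\setminus\{0\}$ for which $\pi_a$ and $\pi_{-a}$ are both inner faithful. In particular, the property (T) discrete quantum group $\hat\G$ is residually finite.
\end{theorem}

\begin{proof}
Take $a$ from Lemma \ref{lem:noncyc}. By Lemma \ref{lem:cyc}, the Hopf images of $\pi_{\pm a}$ are infinite. By Proposition \ref{prop:NST}, they equal $\G$.
\end{proof}

Theorem A follows from Proposition \ref{prop:stark}, Proposition \ref{prop:G} and Theorem \ref{thm:main}.

\section{Quantum expanders and subfactors}\label{sec:expanders}

In this section $n=3$, and $a$ is as in Theorem \ref{thm:main}. Put $\chi=\chi_u$. This element is normal, since the fusion rules are commutative.

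\subsection{Spectral gap}

The next estimate is a concrete form of the \.Zuk-type argument of \cite{VV19}.

\begin{lemma}\label{lem:gap}
Let $z$ be an eigenvalue of $\chi/d$ in a $*$-representation of $\cO(\G)$. Then $|z|=1$ or $|z|\le1/([2]-1)$.
\end{lemma}

\begin{proof}
Let $\eta$ be a unit eigenvector. By the proof of Lemma \ref{lem:scalar}, the reduced state of $T$ on each single factor commutes with $X$ and $Z$, so it is $\tr$. By \eqref{eq:partial}, its reduced density matrix on the first two factors is $p_2/d=(q-R)/(d[2])$. Since $T$ is fixed by $u^{\otimes3}$, we have $(T^*\otimes1)u_{14}u_{24}=(T^*\otimes1)u_{34}^*$. Apply this to $T\otimes\eta$ and pair with $\eta$. We get
\[
\bar z=z^2+\frac1{[2]}\sum_{g\in A\setminus\{0\}}E(g)\ip{x_g^*\eta}{y_g\eta},
\]
where $x_g=(\tr\otimes\id)((L(g)\otimes1)u)$ and $y_g=(\tr\otimes\id)((\tilde L(g)\otimes1)u)$. The $L(g)$ form an orthonormal basis of $B(\cH)$, and so do the $\tilde L(g)$. Hence $\sum_gx_gx_g^*=\sum_gy_g^*y_g=1$. Also $x_0=y_0=\chi/d$. The Cauchy--Schwarz inequality now gives $|z|-|z|^2\le(1-|z|^2)/[2]$, which is the claim.
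\end{proof}

\subsection{Irreducible representations and their channels}

Write $\doteq$ for equality up to a scalar of modulus one. Put $U=\pi_a(u)$ and $U'=\pi_{-a}(u)$. Since $R(a)^*\doteq R(-a)$, we have $U'\doteq U_{21}^*$.

On $\cH\otimes\cH^{\otimes k}$, the unitary $U_{0k}\cdots U_{01}$ is the image of $u$ under a tensor power of $\pi_a$. Up to a scalar, its adjoint is $U'_{10}\cdots U'_{k0}$, which is $\pi_{-a}(u^{\otimes k})$ with its legs exchanged. Realise the irreducible representation $u^\mu$ of $\G$ inside some $u^{\otimes k}$. Then $\cH_\mu\subset\cH^{\otimes k}$ is invariant under this tensor power of $\pi_a$, and we let $\rho_\mu$ be the restriction. Define $\rho'_\mu$ in the same way, with $a$ and $-a$ exchanged. By construction, and then by taking tensor powers of $u$,
\begin{equation}\label{eq:duality}
\rho_\mu(u)\doteq\pi_{-a}(u^\mu)_{21}^*,\qquad\rho_\mu(u^\lambda)\doteq\rho'_\lambda(u^\mu)_{21}^* .
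\end{equation}

\begin{proof}[Proof of Theorem B]
\emph{Irreducibility and expansion.} The channel
\[
\Phi_\mu(y)=(\tr\otimes\id)\big(\rho_\mu(u)(1\otimes y)\rho_\mu(u)^*\big)
\]
is bistochastic and has $d^2$ Kraus operators. It is the image of $\chi/d$ in the $*$-representation $\rho_\mu\otimes\bar\rho_\mu$ on $B(\cH_\mu)$, so it is a normal operator.

Suppose that $\Phi_\mu(y)=zy$ with $y\neq0$ and $|z|=1$. Comparing $2$-norms gives $\rho_\mu(u)(1\otimes y)\rho_\mu(u)^*=z(1\otimes y)$. By \eqref{eq:duality}, the projection onto the line $\C y\subset\cH_{\mu\otimes\bar\mu}$ commutes with $\pi_{-a}(u^\mu\otimes\bar u^\mu)$. As $\pi_{-a}$ is inner faithful, this line is a one-dimensional representation of $\G$. It is therefore trivial, and $y$ is a scalar.

It follows that the only fixed points of $\Phi_\mu^*\Phi_\mu$ are the scalars. Since $\chi^*\chi\in\cO(P\G)$, the representation $\rho_\mu$ is irreducible, even on $\cO(P\G)$. The same holds for $\rho'_\mu$.

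By Lemma \ref{lem:gap}, the norm of $\Phi_\mu$ on traceless matrices is at most $r=1/([2]-1)$. For a projection $p$ with $\tr p=t$, this gives $\tr((1-p)\Phi_\mu(p))\ge(1-r)t(1-t)$. Hence $h_Q(\Phi_\mu)\ge(1-r)/2$. For $m=2$ we have $[2]=2\sqrt2$, so $r=(1+2\sqrt2)/7$ and $h_Q(\Phi_\mu)\ge(3-\sqrt2)/7$.

\emph{Convergence of traces.} Fix $\lambda\ne0$. By \eqref{eq:duality},
\[
\|(\id\otimes\tr)\rho_\mu(u^\lambda)\|^2=d_\mu^{-2}\|\rho'_\lambda(\chi_\mu)\|^2=d_\mu^{-2}\|\rho'_\lambda(\chi_{\mu\otimes\bar\mu})\| .
\]
The element $d_\mu^{-2}\chi_{\mu\otimes\bar\mu}$ is a convex combination of the $\chi_\nu/d_\nu$ with $\nu$ in the root lattice. The weight of each fixed $\nu$ is at most $d_\nu^2/d_\mu^2$, which tends to $0$. The finite-dimensional representation $\rho'_\lambda$ has no $\cO(P\G)$-invariant vectors. So the right side tends to $0$ by Proposition \ref{prop:known}. This proves that $\tr\circ\rho_\mu\to h$.

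\emph{Distance from mixed unitary channels.} Let $x=\sum c_{ij}u_{ij}$ with $h(x^*x)=1$. By the fusion rules, the fixed vectors of $\bar u\otimes u\otimes\bar u\otimes u$ are spanned by the two non-crossing pairings, exactly as for the classical group $U(d)$. Hence
\[
h\big((x^*x)^2\big)=\int_{U(d)}\Big|\sum c_{ij}g_{ij}\Big|^4\,dg>1 .
\]
The inequality is strict because the integrand vanishes somewhere, as one sees from the singular value decomposition of $(c_{ij})$. So $|x|\neq1$, and therefore $h(|x|)<1$. By compactness, $c_2=\max_xh(|x|)<1$.

By the convergence of traces, $\|\rho_\mu(x)\|_2\to1$ and $\tr|\rho_\mu(x)|\to h(|x|)$, uniformly in $x$. Let $\Pi$ be the orthogonal projection of $B(\cH_\mu)$ onto the span of the $\rho_\mu(u_{ij})$. For any unitary $y$,
\[
\|\Pi y\|_2=\max_x\frac{|\tr(\rho_\mu(x)^*y)|}{\|\rho_\mu(x)\|_2}\le c_2+o(1).
\]
Thus the Choi state of any mixed unitary channel gives $\Pi$ weight at most $c_2^2+o(1)$, whereas the Choi state of $\Phi_\mu$ gives it weight $1$. The diamond distance is therefore at least $2(1-c_2^2)-o(1)$.
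\end{proof}

\subsection{A hyperfinite subfactor}

\begin{proof}[Proof of Corollary C]
Since $\G$ is of Kac type, $U=\pi_a(u)$ is bi-unitary. It therefore defines a vertex model commuting square in $M_7\otimes M_7$, and a hyperfinite subfactor of index $49$. By \cite{Ban98}, the standard invariant of this subfactor is the lattice of endomorphism algebras of the alternating products $u\otimes\bar u\otimes u\otimes\cdots$, taken over the Hopf image of $\pi_a$. The Hopf image is $\G$. By the proof of Proposition \ref{prop:G}, this lattice is that of $U_q(3)$, and hence that of $SU_q(3)$. The subfactor is irreducible because $u$ is.
\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{Other parameters}

Theorem \ref{thm:main} applies to every unitary pair, but we have proved unitarity only for $(3,2)$. Stark's conjecture for real quadratic fields predicts that all pairs are unitary; see \cite{RW26,AFK26}, and also the recent preprint \cite{SU26}, which we have not used. This would give infinitely many residually finite property (T) quantum groups with the fusion rules of $SU(n)$ for each odd $n\ge3$.

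\subsection{The Higman--Sims graph and quantum Schreier graphs}

Two questions from \cite[Section 6]{BCV25} are not settled here. We do not construct large finite-dimensional coideals, and so we obtain no new quantum Schreier graphs. Nor do we decide whether the dual of the quantum automorphism group of the Higman--Sims graph is residually finite.

\subsection{Optimal expansion}

In the regular representation of $\hat\G$, the element $\chi/7$ has norm $3/7$. Our bound for $\Phi_\mu$ on traceless matrices is $(1+2\sqrt2)/7$. It is natural to ask whether the bound $3/7$ holds, which would make these channels quantum analogues of Ramanujan complexes.

\begin{thebibliography}{BBCY20}

\bibitem[AFK26]{AFK26} M. Appleby, S. T. Flammia and G. S. Kopp, \emph{The twisted convolution identity and ghost $r$-SICs from finite quantum dilogarithms}, arXiv:2609.39192.

\bibitem[ALW18]{ALW18} Y. Arano, T. de Laat and J. Wahl, \emph{Howe--Moore type theorems for quantum groups and rigid C*-tensor categories}, Compos. Math. 154 (2018).

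\bibitem[Ara18]{Ara18} Y. Arano, \emph{Unitary spherical representations of Drinfeld doubles}, J. Reine Angew. Math. 742 (2018).

\bibitem[Ban98]{Ban98} T. Banica, \emph{Hopf algebras and subfactors associated to vertex models}, J. Funct. Anal. 159 (1998).

\bibitem[BB10]{BB10} T. Banica and J. Bichon, \emph{Hopf images and inner faithful representations}, Glasg. Math. J. 52 (2010).

\bibitem[BBCY20]{BBCY20} A. Bhattacharya, M. Brannan, A. Chirvasitu and S. Wang, \emph{Property (T), property (F) and residual finiteness for discrete quantum groups}, J. Noncommut. Geom. 14 (2020).

\bibitem[BCV25]{BCV25} M. Brannan, E. Culf and M. Vernooij, \emph{Quantum expanders and property (T) discrete quantum groups}, arXiv:2502.01974.

\bibitem[Bra12]{Bra12} M. Brannan, \emph{Approximation properties for free orthogonal and free unitary quantum groups}, J. Reine Angew. Math. 672 (2012).

\bibitem[EG99]{EG99} P. Etingof and S. Gelaki, \emph{On the exponent of finite-dimensional Hopf algebras}, Math. Res. Lett. 6 (1999).

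\bibitem[Fim10]{Fim10} P. Fima, \emph{Kazhdan's property T for discrete quantum groups}, Internat. J. Math. 21 (2010).

\bibitem[FMP17]{FMP17} P. Fima, K. Mukherjee and I. Patri, \emph{On compact bicrossed products}, J. Noncommut. Geom. 11 (2017).

\bibitem[FV93]{FV93} L. Faddeev and A. Yu. Volkov, \emph{Abelian current algebra and the Virasoro algebra on the lattice}, Phys. Lett. B 315 (1993).

\bibitem[GJ89]{GJ89} D. M. Goldschmidt and V. F. R. Jones, \emph{Metaplectic link invariants}, Geom. Dedicata 31 (1989).

\bibitem[Har08]{Har08} A. W. Harrow, \emph{Quantum expanders from any classical Cayley graph expander}, Quantum Inf. Comput. 8 (2008).

\bibitem[Has07]{Has07} M. B. Hastings, \emph{Random unitaries give quantum expanders}, Phys. Rev. A 76 (2007).

\bibitem[Izu02]{Izu02} M. Izumi, \emph{Non-commutative Poisson boundaries and compact quantum group actions}, Adv. Math. 169 (2002).

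\bibitem[Jim86]{Jim86} M. Jimbo, \emph{A $q$-analogue of $U(\mathfrak{gl}(N+1))$, Hecke algebra, and the Yang--Baxter equation}, Lett. Math. Phys. 11 (1986).

\bibitem[Mar73]{Mar73} G. A. Margulis, \emph{Explicit constructions of expanders}, Problemy Pereda\v ci Informacii 9 (1973).

\bibitem[Mar91]{Mar91} G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem[NT13]{NT13} S. Neshveyev and L. Tuset, \emph{Compact Quantum Groups and Their Representation Categories}, Soc. Math. France, 2013.

\bibitem[PV15]{PV15} S. Popa and S. Vaes, \emph{Representation theory for subfactors, $\lambda$-lattices and C*-tensor categories}, Comm. Math. Phys. 340 (2015).

\bibitem[RV24]{RV24} L. Rollier and S. Vaes, \emph{Quantum automorphism groups of connected locally finite graphs and quantizations of discrete groups}, Int. Math. Res. Not. (2024).

\bibitem[RW26]{RW26} D. Radchenko and C. Wheeler, \emph{Real quadratic fields and finite quantum dilogarithms I}, arXiv:2609.21892.

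\bibitem[Shi78]{Shi78} T. Shintani, \emph{On certain ray class invariants of real quadratic fields}, J. Math. Soc. Japan 30 (1978).

\bibitem[Sta80]{Sta80} H. M. Stark, \emph{$L$-functions at $s=1$. IV. First derivatives at $s=0$}, Adv. Math. 35 (1980).

\bibitem[SU26]{SU26} \emph{Stark units for real quadratic fields and reciprocity laws}, preprint, Hexagon 2610.00186 (2026).

\bibitem[Tat84]{Tat84} J. Tate, \emph{Les conjectures de Stark sur les fonctions $L$ d'Artin en $s=0$}, Birkh\"auser, 1984.

\bibitem[Tom06]{Tom06} R. Tomatsu, \emph{Amenable discrete quantum groups}, J. Math. Soc. Japan 58 (2006).

\bibitem[Tom07]{Tom07} R. Tomatsu, \emph{A characterization of right coideals of quotient type and its application to classification of Poisson boundaries}, Comm. Math. Phys. 275 (2007).

\bibitem[VV19]{VV19} S. Vaes and M. Valvekens, \emph{Property (T) discrete quantum groups and subfactors with triangle presentations}, Adv. Math. 345 (2019).

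\end{thebibliography}

\end{document}
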